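# SIEGEL DISKS WITH NO CRITICAL POINT ON THE BOUNDARY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $\Delta$ be a Siegel disk compactly contained in the domain of a holomorphic map $f$. We prove that if the rotation number satisfies the Brjuno condition, then the boundary of $\Delta$ contains a critical point or is a Jordan curve. No global hypothesis on $f$ is needed. We also prove, for every rotation number, that $f$ is injective on the boundary if no critical point lies there.

## 1. INTRODUCTION

Let $f:U\to\mathbf C$ be holomorphic on an open subset of the plane. By a *Siegel disk* we mean an invariant domain $\Delta$, with compact closure in $U$, on which $f$ is conformally conjugate to the rotation $\zeta\mapsto e^{2\pi i\alpha}\zeta$ of the unit disk. The *rotation number* $\alpha\in(0,1)$ is irrational, and we write $p_k/q_k$ for its convergents. It satisfies the *Brjuno condition* if $\sum(\log q_{k+1})/q_k<\infty$.

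Two problems about $\partial\Delta$ date from the early 1980s. One asks when it contains a critical point. The other asks when it is a Jordan curve; Douady and Sullivan conjectured that for rational maps it always is. Ghys [G] linked the two problems, and Herman [H] extended his argument as follows. Let $\mathcal H$ be the class of rotation numbers for which every analytic circle diffeomorphism is analytically linearizable. It contains the diophantine numbers and is a proper subset of the Brjuno numbers [Y2].

**Theorem** (Herman, 1985). *If an invariant Fatou component of a rational map of degree at least two is a Siegel disk with rotation number in $\mathcal H$, then the map is not injective on any neighborhood of its boundary.*

Rogers [R1] announced that a polynomial is injective on $\partial\Delta$ whenever $\partial\Delta$ contains no critical point. His full paper [R2] leaves open one alternative, in which $\partial\Delta$ is a Lakes of Wada continuum. A critical point was later found on the boundary by Graczyk and Świątek [GS] for bounded type, and by Chéritat and Roesch [CR] for $\alpha\in\mathcal H$ and polynomials with two critical values.

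Outside $\mathcal H$ there need not be a critical point on the boundary. The boundary can then be a smooth curve [ABC]. It can also be a pseudo-circle, as in Chéritat's examples [C], where $f$ is injective.

**Question.** If the boundary of a Siegel disk contains no critical point, when must it be a Jordan curve?

The Jordan property is known for rational maps and bounded type [Z1], and for polynomials and almost every $\alpha$ [Z2]. For quadratic polynomials it is known for high type [Ch, SY], and a recent preprint [BT] treats every Brjuno number. These proofs use the global form of the map. Our first theorem is the statement announced by Rogers, for an arbitrary holomorphic map.

**Theorem 1.** *If $\partial\Delta$ contains no critical point, then $f^{q_k}$ tends to the identity uniformly on $\overline\Delta$, and $f$ is injective on a neighborhood of $\overline\Delta$.*

The main result is that the Brjuno condition then excludes every wild boundary.

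**Theorem 2.** *Suppose that $\alpha$ satisfies the Brjuno condition or, more generally, that for some $C$*
$$\log q_{k+1}\le q_k^{\,C}\quad\text{for all large }k.\tag{$*$}$$
*If $\partial\Delta$ contains no critical point, then $\partial\Delta$ is a Jordan curve.*

**Comments.** Chéritat's examples show that some condition on $\alpha$ is necessary. We do not claim that $(*)$ is optimal, and we prove nothing about the topology of boundaries that contain a critical point. For rational maps the condition on $\alpha$ can be dropped; see Section 7.

The use of external circle maps is due to Ghys, Herman and Pérez-Marco [P1]. Section 2 adapts Pérez-Marco's quasi-invariant curves, with which he obtained the convergence in Theorem 1 for injective maps [P2]. The renormalization follows Yoccoz [Y1, Y2], and estimates like (9) below appear in [Ch, SY, BT]. The comparison of metrics in Section 3 is close in spirit to [Ye].

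The new mechanism is in Sections 4–6. Failure of local connectivity forces infinitely many renormalizations to be doubly exponentially close to the identity. Condition $(*)$ allows this only finitely often.

## 2. The disk seen from outside

Let $\mathbf H$ be the upper half-plane. *Height* means imaginary part. The letters $c,C$ denote positive absolute constants unless we say otherwise. We use Koebe's theorems freely. In particular, if $\psi$ is univalent on $\mathbf H$ and commutes with $z\mapsto z+1$, then at heights $y\ge1$
$$\psi(z)=z+\text{const}+O(e^{-2\pi y}),\qquad \psi'(z)=1+O(e^{-2\pi y}).\tag{1}$$

A *lifted disk* is a domain $S=\varphi(\mathbf H)$, where $\varphi$ is univalent, commutes with $z\mapsto z+1$, and has imaginary part bounded below. A Siegel disk centered at $0$ gives one through $\zeta=e^{2\pi iz}$. The *turn by* $b\in\mathbf R$ is the map $z\mapsto\varphi(\varphi^{-1}(z)+b)$ of $S$. We conjugate by $z\mapsto-\bar z$ whenever we need to change the sign of a turn. This affects neither heights nor diameters.

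For $0<t\le1$ put $S_t=\varphi(\{\operatorname{Im}z>t\})$. Let $\Psi=\Psi_t$ map the lower half-plane conformally onto $\mathbf C\setminus\overline{S_t}$, commuting with $z\mapsto z+1$. The minimum principle gives
$$\operatorname{Im}\Psi(w)\ge\inf\operatorname{Im}S+\operatorname{Im}w.\tag{2}$$
Each turn $A$ induces an analytic diffeomorphism $\hat A=\Psi^{-1}A\Psi$ of $\mathbf R$.

Let $A$ and $B$ be the turns by $\beta\in(0,1)$ and by $\gamma$, where $|\gamma|<\beta$. Put $X=A-\mathrm{id}$ and $m(x)=\hat A(x)-x\in(0,1)$. The pair $(A,B)$ has *width* $K$ if, for all $t$ and all real $x$, the maps $\hat A$ and $\hat B$ extend univalently to
$$D_x=\{w:|w-x|<Km(x)\},$$
with $|\hat A'-1|\le1/(10K)$ there. The pair is *long* if the maps $\hat A^j$, $|j|\le300/\beta$, also extend univalently to these disks. We always assume that $K$ exceeds a large absolute constant.

For $0<r\le1/4$ let
$$V(r)=\overline{S_t}\cup\Psi(\{x+iy:-rKm(x)<y<0\}).$$
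Put $\lambda=1/100$.

**Lemma 1.** *Let $(A,B)$ have width $K$.*

(a) *The maps $A,B$ extend holomorphically to $V(1/4)$, where $X\ne0$, $|X'|\le C/K$ and $|B-\mathrm{id}|\le C|X|$. The map $B$ is injective on $V(2\lambda)$. In the long case, $A^j(V(2\lambda))\subset V(1/8)$ for $|j|\le300/\beta$.*

(b) *A primitive $\theta$ of $1/X$ is univalent on $V(1/4)$. For $\lambda/2\le r\le1/4$, the set $\Sigma(r)=\theta(V(r))$ is the region above a $1/5$-Lipschitz graph of period $1/\beta$. The graphs for $r$ and $2r$ are at least $cK$ apart.*

(c) *If $z\in V(1/8)$, then $V(1/4)$ contains the disk of radius $cK|X(z)|$ about $z$.*

*Proof.* The extensions are obtained by conjugating with $\Psi$. Note that $|m'|\le1/(10K)$.

Let $g$ be $\hat B$ or, in the long case, $\hat A^j$. It commutes with $\hat A$, so it maps $[x,x+m(x)]$ onto $[gx,gx+m(gx)]$. By Koebe it maps the disk of radius $2\lambda Km(x)$ about $x$ into the disk of radius $4\lambda Km(gx)$ about $gx$. This proves the inclusion in (a). If points of two such disks have the same image, then the centers $x_1,x_2$ are at most $K/5$ steps of $\hat A$ apart. Both points then lie in $D_{x_1}$, so they coincide.

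Put $d=\hat B-\mathrm{id}$ and $Y=\hat A-\mathrm{id}$. We have $|d(x)|\le2m(x)$ and $\hat B(w+Y(w))-\hat B(w)=Y(\hat Bw)$. On $\frac12D_x$, as long as $\hat Bw\in D_x$, Koebe's theorem gives $|d'|\le C(m(x)+|d|)/(Km(x))$. Integration along radii gives $|d|\le Cm(x)$ there.

Let $w=x-irKm(x)$ with $\lambda/2\le r\le1/4$, and let $z=\Psi(w)$. Koebe's theorem for $\Psi$ gives
$$\left|\frac{X(z)}{\Psi'(w)m(x)}-1\right|\le\frac1{30},\qquad|X'(z)|\le\frac CK,\qquad|B(z)-z|\le C|X(z)|.\tag{3}$$
Thus $X$ has winding number zero along $\partial V(1/4)/\mathbf Z$. Since $X(i\infty)=\beta$, the argument principle and the maximum principle complete (a).

We have $\theta(z+1)=\theta(z)+1/\beta$. By (3), $\theta$ maps the curves $\partial V(r)$ injectively onto graphs with the stated properties. The argument principle for $e^{2\pi i\beta\theta}$ gives (b). The one-quarter theorem for $\theta^{-1}$ gives (c). $\square$

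**Lemma 2.** *Let $(A,B)$ have width $K$. There is a lifted disk $S^+=\varphi^+(\mathbf H)$, with $\inf\operatorname{Im}S^+=c_0K$ for an absolute $c_0>0$, whose turn by $\gamma/\beta$ extends univalently to $\mathbf H$. The map $\chi:S^+\to S$ defined by $\chi(\varphi^+(z))=\varphi(\beta z)$ has the following properties.*

(a) *If $A$ and $A^{-1}$ are uniformly continuous on $S$, then $\chi$ is uniformly continuous on bounded sets.*

(b) *In the long case, $\chi$ extends univalently to $\{w\in\mathbf H:|\operatorname{Re}w|<10(1/\beta+\operatorname{Im}w)\}$. There $\operatorname{Im}\chi\ge\inf\operatorname{Im}S-K\sup_{t,x}m$.*

*Proof.* Fix the primitive $\theta$ on $S$, and put $\Theta=\theta^{-1}$. The mean height of $\Theta$ on the line at height $y$ is $\beta y+\text{const}$. By (2), the graphs of Lemma 1 therefore stay in a bounded range of heights as $t\to0$. Pass to a limit along a sequence of values of $t$, keeping the notation $\Sigma(r)$. The maps $\Theta$, $\mathbf A=\theta A\Theta$ and $\mathbf B=\theta B\Theta$ continue maps that do not depend on $t$. Their estimates persist in the limit, and now $\theta(S)\subset\Sigma(\lambda/2)$. Add a constant to $\theta$ so that $0\in\partial\Sigma(2\lambda)$.

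On $\Sigma(1/8)$, both $\mathbf A-\mathrm{id}-1$ and $\mathbf A'-1$ are $O(1/K)$, and $|\mathbf B-\mathrm{id}|\le C$. Glue the sides of the strip between the imaginary axis and its image under $\mathbf A$. The quotient is quasiconformally a half-infinite cylinder. Uniformizing it gives a Fatou coordinate $W$, with $W\mathbf A=W+1$. This map is univalent on the set of points whose orbits reach the strip within $\Sigma(1/8)$. That set includes $\theta(S)$ and $\Sigma(2\lambda)\cap\{|\operatorname{Re}\theta|<cK\}$. By Koebe, $W'=1+O(1/K)$ at the center of any disk of radius $cK$ in its domain.

Put $\varphi^+(z)=W\theta\varphi(\beta z)$. The heights in $S^+$ are bounded below, by the estimate on $W'$ along the strip. Since $S^+$ is connected and periodic, every point of
$$\Pi=\{\operatorname{Im}w>\inf\operatorname{Im}S^+-c_0K\}$$
is within $c_0K+1$ of $S^+$. For small $c_0$, the cylinder $\Pi/\mathbf Z$ is therefore covered by the image of the part of the strip in $\Sigma(\lambda)$. There $\mathbf B$ induces an injective map, which extends the turn by $\gamma/\beta$. A vertical translation, made at the end of the proof, takes $\Pi$ to $\mathbf H$.

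On a bounded subset of $S^+$, the map $\chi$ has the form $A^j\Theta W^{-1}(w-j)$, with $j$ bounded and $W^{-1}(w-j)$ near the strip. This proves (a).

In the long case $W$ is defined on $\Sigma(2\lambda)\cap\{|\operatorname{Re}\theta|<100(1/\beta+\operatorname{Im}\theta)\}$. Indeed, an orbit starting at height at least $1/\beta$ reaches the strip before losing half its height. Any other orbit reaches it within $300/\beta$ steps, and Lemma 1(a) applies. Hence $W'=1+O(1/K)$ on $\Sigma(\lambda)\cap\{|\operatorname{Re}\theta|<50(1/\beta+\operatorname{Im}\theta)\}$.

Normalize $W$ to fix the point of $\partial\Sigma(\lambda)$ on the imaginary axis. The image of the lower boundary of the last region is at distance at least $cK$ from $S^+$, so it misses $\Pi$. The images of the two sides have nearly their original slopes. Thus $\Theta W^{-1}$ is defined on the cone in (b), and (2) gives the bound on its height. $\square$

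## 3. Injectivity on the boundary

Suppose that $\partial\Delta$ contains no critical point, and let $S$ be the lift of $\Delta$. Let $A$ and $B$ be the turns by $\beta=q_k\alpha-p_k$ and $\gamma=q_{k+1}\alpha-p_{k+1}$, reflected so that $\beta>0$.

**Proposition 3.** *For each $K$, the pair $(A,B)$ has width $K$ for all large $k$. Moreover $\sup_S|X|\to0$ as $k\to\infty$.*

*Proof.* We may take $K$ to be a large integer. Constants in this proof may depend on $f$, but not on $t$, $k$ or $K$. Choose an open set $\Omega$ with $\overline\Delta\subset\Omega\Subset U$ and $f'\ne0$ on $\overline\Omega$.

*Step 1: inverse branches almost contract.* Let $\Delta_t$ be the invariant disk corresponding to $S_t$. Let $\rho$ be the hyperbolic metric of $\mathbf C\setminus\overline{\Delta_t}$, of curvature $-1$. We identify the universal cover of this domain with the lower half-plane by $e^{2\pi i\Psi}$, and write $d$ for hyperbolic distance.

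On $\Omega\setminus f^{-1}(\overline{\Delta_t})$ put $u=\log(\rho/f^*\rho)$. This function tends to $0$ at $\partial\Delta_t$ and to $-\infty$ at the other points of $f^{-1}(\partial\Delta_t)$. It is at most some $C_0>0$ on $\partial\Omega$. Its hyperbolic Laplacian is $1-e^{-2u}$, so $u\le C_0$ everywhere. Where $u>0$, the Laplacian is therefore at least $s(s-1)u$, for a fixed $s>1$.

Choose a finite subset of $\partial\Omega$ that comes within hyperbolic distance $1$ of every point of $\partial\Omega$, for all $t$. Add a point of the unbounded component of $\mathbf C\setminus\overline\Omega$. Let $\mathcal A$ be the set of all lifts of these points. The hyperbolic Laplacian of $(\cosh d(\cdot,a))^{-s}$ is at most $s(s-1)$ times that function. The maximum principle gives
$$u\le C\sum_{a\in\mathcal A}e^{-s\,d(\cdot,a)}.\tag{4}$$

*Step 2: pulling back disks.* Put $R=K^3$ and $Q=3q_{k+1}$. Let $g$ be the diffeomorphism of $\mathbf R$ induced by $f^{-1}$ on $\partial\Delta_t$. Call an interval *standard* if it has the form $[\hat A^{-R}x,\hat A^Rx]$. If $J$ is standard, so are the intervals $J_j=g^j(J)$. For $0\le j\le Q$ they cover each point of $\mathbf R/\mathbf Z$ at most $CR$ times.

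Fix $\varepsilon>0$ with $\varepsilon$ and $R\varepsilon^{s-1}$ small. Call $t$ *good* if the harmonic measure $\omega(a,J)$ is at most $\varepsilon$ for every $a\in\mathcal A$ and every standard $J$. Assume that $t$ is good. The added point of $\mathcal A$ then shows that $|J|\le C\varepsilon$.

Let $r(x)\le1/2$ be the largest radius of a disk about $x$ to which all $g^j$, $0\le j\le Q$, extend, mapping the lower half-disk into the lift of $\Omega\setminus\overline{\Delta_t}$. These extensions are univalent, being reflected inverse branches. The function $r$ is positive and continuous. We claim that
$$r(x)\ge\operatorname{dist}(x,\partial J)/20\qquad(x\in J,\ J\text{ standard}).\tag{5}$$

Otherwise let $x_0$ minimize $r(x)/\operatorname{dist}(x,\partial J)$, and put $r_0=r(x_0)$. For real $x$ with $|x-x_0|\le2r_0$ we have $r(x)\ge0.9r_0$. Koebe's theorem gives
$$(g^j)'(x)\,r_0\le C\operatorname{dist}(g^jx,\partial J_j).$$
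Let $O_j$ be the horodisk at $g^jx$ of diameter $4(g^j)'(x)r_0$. Every point of $\overline{O_j}$ in the half-plane sees $J_j$ with harmonic measure at least $c$. In particular $O_j$ misses $\mathcal A$.

Continue the curves $z_j(y)=g^j(x-iy)$ from $y=0$ towards $y=2r_0$, as long as each $z_j(y)$ lies in the horodisk at $g^jx$ of diameter $2(g^j)'(x)y$. The point $z_j(y)$ is then at distance at least $\log(2r_0/y)$ from $\partial O_j$. Harnack's inequality gives
$$e^{-d(z_j(y),a)}\le C(y/r_0)\,\omega(a,J_j).$$
So the curves stay away from $\partial\Omega$, and (4) gives
$$\sum_{j=1}^Q\max\{u(z_j(y)),0\}\le C(y/r_0)^sR\varepsilon^{s-1}.$$
The hyperbolic speed of $z_j$ is therefore at most $(1+C(y/r_0)^sR\varepsilon^{s-1})/y$.

The logarithm of the diameter of the horocycle at $g^jx$ through a point is a $1$-Lipschitz function of that point. Integrating from $y=0$, we find that this diameter at $z_j(y)$ is at most $\frac32(g^j)'(x)y$. Hence the continuation never stops. It extends every $g^j$ to the disk of radius $2r_0$ about $x_0$, a contradiction. This proves (5).

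*Step 3: the width.* As in the classical real bounds, we start from a shortest interval. Let $m$ take its minimum $m_*$ at $x_*$, so that $\hat A'(x_*)=1$. By (5), the maps $g^j$, $j\le Q$, are univalent on the disk of radius $Rm_*/20$ about $x_*$. On the disk of radius $100Km_*$ they satisfy $|(g^j)''/(g^j)'|\le C/(Rm_*)$.

Up to integers, $\hat A^{-1}=g^{q_k}$ and $\hat B^{-1}=g^{q_{k+1}}$. Thus $|\hat A'-1|\le CK/R$ on that disk. The intervals $g^j([x_*,\hat Ax_*])$, $j\le2q_{k+1}$, cover $\mathbf R/\mathbf Z$, and $g^j$ commutes with $\hat A$ and $\hat B$. Transport by these nearly affine maps gives the conditions of width $K$ at every $x$, for this value of $t$. It also shows that no $D_x$ contains a point of $\mathcal A$.

*Step 4: every $t$ is good.* The proof of Lemma 1 applies to each good $t$ separately. Let $z$ be a point of $S_t$, or one of the points $\Psi(x-10im(x))$. In either case $\operatorname{dist}(z,S_t)\le C|X(z)|$ with $C$ absolute, by Koebe.

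Fix $\delta>0$, and choose $t_\delta$ so that every point of $S$ is within $\delta$ of $S_{t_\delta}$. If $|X(z)|\ge\delta$, Lemma 1(a),(c) give a point of $S_{t_\delta}$ at which the extension of $X$ has modulus at least $\delta/2$. At this point it agrees with the original $X$, since both are continuations along a segment of a lift of $f^{q_k}$, up to an integer. That integer is zero: by (3) and the maximum principle, or by injectivity of $\theta$ modulo its period, $|X|<1/2$ there when $K$ and $k$ are large. But $X\to0$ uniformly on $S_{t_\delta}$ as $k\to\infty$. Hence $|X(z)|\to0$, uniformly in $z$ and in good $t$.

It follows that $d(x-10im(x),\mathcal A)\to\infty$ uniformly. Since $a\in\mathcal A$ lies outside $D_x$,
$$\omega(a,[x,\hat Ax])\le Ce^{-d(a,\,x-10im(x))}.$$
For large $k$, a good $t$ therefore satisfies $\omega(a,J)\le\varepsilon/2$ for all standard $J$. The value $t=1$ is good for large $k$, and the supremum of these harmonic measures is continuous in $t$. So every $t\in(0,1]$ is good. $\square$

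*Proof of Theorem 1.* Proposition 3 gives $f^{q_k}\to\mathrm{id}$ uniformly on $\overline\Delta$. If two points of $\overline\Delta$ have the same image, they have the same image under every $f^{q_k}$, so they are equal. A map that is injective on a compact set and locally injective near it is injective on a neighborhood of it. $\square$

## 4. Some geometry of periodic vector fields

This section is independent of the preceding ones. The point of the next proposition is that the error is a power of $\log N$, rather than of $N$.

**Proposition 4.** *Let $X$ be holomorphic and $1$-periodic on $\mathbf H$, with $|X|\le1$ and $X(i\infty)=\beta>0$. Put $M(y)=\sup_{\operatorname{Im}z\ge y}|X(z)|$, and suppose $M(1)\ge e^{-N}$, where $N\ge10$. With $E=C(\log N)^2$, the following hold for $y\ge2$.*

(a) *On some horizontal line of height between $y$ and $y+E$, we have $|X|\ge cM(y+E)$.*

(b) *Every arc of a solution of $\dot z=iX(z)$ contained in $\{2\le\operatorname{Im}z\le y\}$ has diameter at most $C(y+E)$.*

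*Proof of* (a). Let $z_j$ be the zeros of $X$ modulo $\mathbf Z$, and $y_j$ their heights. Let $\nu(y)$ be the number of zeros above height $y$, and let $n(y)$ be the mean of $\log|X|$ at height $y$. Jensen's formula reads
$$n(y)=\log\beta+2\pi\sum_j(y_j-y)^+.$$
Poisson's inequality gives $n(1/2)\ge-CN$. Since $n\le0$, also $\nu(1/2)\le CN$. For $\operatorname{Im}z=y\ge1$, the Poisson–Jensen formula gives
$$\log|X(z)|-n(y)=\sum_{y_j>1/2}\log\left|1-e^{\pm2\pi i(z-z_j)}\right|+O(Ne^{-2\pi y}).\tag{6}$$
The signs are chosen so that the exponentials have modulus at most $1$. Each term is at most $\log2$. It is at least $\log(1-e^{-2\pi|y-y_j|})$, whose integral in $y$ is bounded. In particular, $|X|\ge e^{-CNy}$ on some line of height in $[y,y+1]$.

Let $L$ be a large constant times $\log N$. Zeros below height $y-L$ contribute $O(1)$ to (6). Hence for $y\ge2L$
$$\log M(y)\le n(y)+C\nu(y-L)+C,\tag{7}$$
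and on some line of height in $[y,y+1]$
$$\log|X|\ge n(y)-C\nu(y-L)-C.\tag{8}$$

Call a positive multiple $y$ of $4L$ *regular* if $\nu(y-2L)\le2\nu(y+2L)$. At most $C\log N$ multiples are not regular. For regular $y$, the difference $n(y)-n(y+L)\ge2\pi L\nu(y+2L)$ absorbs the terms in $\nu$. Thus $|X|\ge cM(y+L)$ on the line in (8). This proves (a).

*Proof of* (b). We bound the winding of one solution, whose translates confine all the others.

*Step 1: an inequality for loops.* Let $\ell$ be a rectifiable Jordan curve in $\mathbf H/\mathbf Z$ that separates the two ends and avoids the zeros. Let $y_*$ be its greatest height, and suppose that the region above it contains at most $v$ zeros. We claim that
$$n(y_*)\ge-\log\int_\ell\frac{|dz|}{|X|}-Cv.$$
Let $\psi$ map $\mathbf H/\mathbf Z$ conformally onto that region. The boundary mean of $\log|\psi'|$ is nonnegative. Jensen's inequality and formula give
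$$-\log\int_\ell\frac{|dz|}{|X|}\le\int_0^1\log|X\circ\psi|=\log\beta+2\pi\sum\operatorname{Im}\psi^{-1}(z_j).$$
By (1) and the one-quarter theorem, $\operatorname{Im}\psi^{-1}(z_j)\le(y_j-y_*)^++C$. This proves the claim.

*Step 2: cutting and doubling.* Solve $\Theta'=X\circ\Theta$ near $i\infty$, with $\Theta(\theta+1/\beta)=\Theta(\theta)+1$. Continue $\Theta$ to the largest upper half-plane on which $\operatorname{Im}\Theta>1$. It is univalent there, since a coincidence of values would persist under upward translation. Normalize so that this half-plane is $\mathbf H$ and $\operatorname{Im}\Theta(0)=1$. Let $\theta_0\ge1$ be the largest number with $\operatorname{Im}\Theta(i\theta_0)=2$. Put $\Gamma=\Theta(i[\theta_0,\infty))$, and call $\Theta(i\theta_0)$ its *tip*.

Add the lower end to $\mathbf C/\mathbf Z$ and remove $\Gamma$. Let $G$ map the strip $\{0<\operatorname{Re}s<1/2\}$ conformally onto the resulting domain, sending $+i\infty$ to the upper end and $-i\infty$ to the tip. Let $Z$ be the union of $\{\operatorname{Im}z\le1\}$, the vertical segment below the tip, and $\Theta(\{|\theta-i\theta_0|\le1/4\})$. Normalize $G$ so that $\sup\operatorname{Im}G^{-1}(Z)=0$.

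The function $\xi=(X\circ G)/G'$ is real on both sides of the strip, because $\Gamma$ is a solution curve. By reflection it is holomorphic and $1$-periodic on $\mathbf H$. Near $i\infty$, the map $\Theta^{-1}G$ takes the strip to one of width $1/\beta$. So $\xi(i\infty)=\beta/2$.

We have $|\xi|\le C$. To see this, flow $X$ from $G(s)$ for complex times of modulus less than $1/16$. If the resulting disk misses $\Gamma$, compose with $G^{-1}$ and apply the Schwarz lemma. If it meets $\Gamma$ at $\Theta(i\theta_1)$, then $\theta_1\ge\theta_0+3/16$. In that case reflect $G^{-1}\Theta$ from a half-disk of radius $1/8$ about $i\theta_1$, and apply the Schwarz lemma again. Using larger half-disks, we obtain at either preimage of any point $\Theta(i\theta_1)$ of $\Gamma$
$$|\xi|\cdot\min(\theta_1-\theta_0,\,1/\beta)\le C.\tag{$\dagger$}$$

*Step 3: a barrier.* Lift the curve $\sigma(t)=G(1/4+it)$, $t\ge1$, to the plane. Since $G$ is injective into the cylinder, Koebe's theorem gives $|\sigma'|\le C$. Hence $|X(\sigma(t))|\le C|\xi(1/4+it)|$.

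The connected set $G^{-1}(Z\setminus\Gamma)$ runs from height $0$ to $-i\infty$. So Brownian motion from $\sigma(1)$ hits $Z$ before $\Gamma$ with probability at least $c$. The point $\sigma(1)$ is within distance $1$ of $(Z\cup\Gamma)+\mathbf Z$. By Beurling's estimate, some such path has diameter at most $C$.

We can therefore prolong $\sigma$ to height $1$ by a path of bounded diameter that misses $\Gamma+\mathbf Z$. In particular $\operatorname{Im}\sigma(1)\le C$, so $\sigma$ crosses a line on which $|X|\ge e^{-CN}$. Thus (6)–(8) apply to $\xi/C$, with $CN$ in place of $N$. Write $\tilde n,\tilde\nu,\tilde M$ for the functions associated with $\xi$.

We may assume $y>\operatorname{Im}\sigma(1)$. Let $t_1$ be the largest $t$ with $\operatorname{Im}\sigma(t)=y$. It suffices to show that $\sigma([1,t_1])$ has horizontal extent at most $C(y+E)$. Indeed, below height $y$ the translates of the prolonged curve then confine $\Gamma$, and the translates of $\Gamma$ confine any solution arc in (b).

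Let $t_0$ be the greater of $1$ and the height of the highest zero of $\xi$, with $t_0=1$ if there is none. By (6), above height $t_0+L$ the function $\xi$ is exponentially close to $\beta/2$ in ratio. So the continuation of $\Theta^{-1}G$ there is $(2s+\text{const}+O(1))/\beta$. Its height on the sides is positive, so its height is at least $1/\beta$ when $\operatorname{Im}s\ge t_0+3L$. Applying (1) to $\Theta(\cdot/\beta)$, we see that $\sigma([t_0+3L,\infty))$ has bounded horizontal extent. Since $|\sigma'|\le C$, it remains to prove
$$\min(t_0,t_1)\le C(y+E).$$

*Step 4: counting.* Let $t$ be regular for $\xi$, with $t+2L<\min(t_0,t_1)$. Put $v=\tilde\nu(t+2L)\ge1$. By (8), $\log|\xi|\ge\tilde n(t)-Cv$ on a line of height in $[t,t+1]$.

Since $\tilde n(t)\ge\log(\beta/2)+4\pi Lv$, the ratio $|\xi|/\beta$ is large on this line. Under $G$ the line gives a crosscut. By $(\dagger)$, its endpoints are within time $C/\min|\xi|$ of the tip. Close the crosscut along $\Gamma$. We obtain a loop $\ell$ separating the ends, with
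$$\int_\ell|dz|/|X|\le\exp(-\tilde n(t)+Cv).$$
It has at most $v$ zeros of $X$ above it, since reflection doubles each zero. Step 1 gives a height $y_*$ with
$$\nu(y_*)\le v,\qquad n(y_*)\ge\tilde n(t)-Cv\ge\tilde n(t+L/2).$$

On the other hand, $\sigma([t_1,\infty))$ crosses the line given by (a). Using (7) for $\xi$, we get
$$n(y+E)\le\log\tilde M(t+3L/2)+C\le\tilde n(t+3L/2)+Cv\le\tilde n(t+L).$$
So $n$ runs through $[\tilde n(t+L),\tilde n(t+L/2)]$ on a subinterval of $[y_*,y+E]$. This range of values has length at least $\pi Lv$, while $|n'|\le2\pi v$ above $y_*$. The subinterval therefore has length at least $L/2$.

Different $t$ give disjoint ranges of values, and hence disjoint subintervals. There are thus at most $2(y+E)/L$ such regular $t$. Adding the irregular ones gives the required bound. $\square$

## 5. The tower and the arithmetic

Assume from now on the hypotheses of Theorem 2. We fix, in this order, a small absolute constant $c_1$, a large constant $\Lambda$, and a large number $a_0$.

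We construct lifted disks $S_n=\varphi_n(\mathbf H)$ and numbers $\alpha_n\in(0,1)$, and put $a_n=\inf\operatorname{Im}S_n$. The turn $F_n$ of $S_n$ by $\alpha_n$ will extend univalently to $\{\operatorname{Im}z>-a_0\}$. By (1),
$$|F_n(z)-z-\alpha_n|\le\Lambda^{-2}e^{-2\pi\operatorname{Im}z}\qquad(\operatorname{Im}z\ge-1).$$
Proposition 3 and Lemma 2, followed by a downward translation, give $S_0$.

Suppose $S_n$ is given, and drop the index $n$. Let $p/q$ be the first convergent of its rotation number with $\beta=|q\alpha-p|\le1/\Lambda$. Then $q\le\Lambda$. Let $A=F^q-p$, reflected to be the turn by $\beta$. Let $B$ be the turn given by the next convergent. The function $X=A-\mathrm{id}$ is holomorphic and periodic on $\mathbf H$, with $|X|\le1$. Define $M(y)$ as in Proposition 4, and note that $\beta\le M(1)$.

**Lemma 5.** *The pair $(A,B)$ is long, of width $K=c\min(a/\beta,\ e^{\pi a}/M(1))$, and $K\sup m\le a/20$.*

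*Proof.* Put $\mu=M(1)e^{-\pi a}$. The map $A$ is injective and preserves $S_t$. By (2) and reflection, $\hat A$ is holomorphic on $|\operatorname{Im}w|\le a/2$. The Schwarz lemma gives $|X-\beta|\le C\mu$ above height $a/2$. With (1) for $\Psi$, this gives $|\hat A-\mathrm{id}-\beta|\le C\mu$ on the two boundary lines, and hence between them.

So $m\le\beta+C\mu$, and $|\hat A'-1|+|\hat A''|\le C\mu$ on $|\operatorname{Im}w|\le a/3$. The sum of $m(\hat A^jx)$ over $|j|\le300/\beta$ is bounded. By induction on $|j|$, the image of $2D_x$ under $\hat A^j$ lies within $3Km(\hat A^jx)$ of $\hat A^jx$, and $\log(\hat A^j)'$ varies on $2D_x$ by at most $C\mu K\le1/10$. These maps are therefore univalent.

Finally, $B$ is $A^j$, with $j\le1/\beta$, composed with an integer translation and at most $\Lambda$ iterates of $F$. The external map of these iterates has derivative close to $1$ on $|\operatorname{Im}w|\le a/3$, by the argument used for $A$. $\square$

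Apply Lemma 2 and translate $S^+$ downward to obtain $S_{n+1}$, with exactly
$$a_{n+1}=c_1\min\bigl(a_n/\beta_n,\ e^{\pi a_n}/M_n(1)\bigr).$$
Our choice of constants ensures that $a_{n+1}\ge2a_n$ and that $F_{n+1}$ is univalent above height $-a_0$. This completes the construction.

The map $\chi=\chi_n$ of Lemma 2 has height at least $a_n/2$ on its cone. Let $T$ be the turn of $S_{n+1}$ by $1/\beta$. Up to an integer it is $F_{n+1}^{\pm q}$. Hence
$$\chi(w+1)=A(\chi(w)),\qquad\chi(Tw)=\chi(w)+1,\qquad|Tw-w-1/\beta|\le e^{-2\pi\operatorname{Im}w}.$$

For $|\operatorname{Re}w|\le3/\beta$ and $y=\operatorname{Im}w\ge4$ we have
$$X(\chi(w))=(1+O(1/y))\,\chi'(w),\qquad|\chi'(w)-\beta|\le C/y.\tag{9}$$
The first estimate is Koebe's theorem on the disk of radius $y/2$ about $w$, applied to $w$ and $w+1$. For $y\ge10/\beta$, the second follows in the same way from $w$ and $Tw$. For smaller $y$, the disk of radius $y/40$ contains no pair $w',Tw'$. Its image then contains no disk of radius $1$, so $|\chi'(w)|\le C/y$.

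Call the level $n$ *flat* if $M_n(1)<\exp(-\exp(a_n^{1/3}))$. At any other level, Proposition 4 applies with $E\le a_n$.

**Lemma 6.** *Only finitely many levels are flat.*

*Proof.* Put $P_n=a_0/(\beta_0\cdots\beta_{n-1})$, so that $a_n\le P_n$. Up to a fixed factor, $1/P_n$ is an error $|q_k\alpha-p_k|$ of the original rotation number. The number $1/P_{n+1}$ corresponds to the first later error that is smaller by a factor of at least $\Lambda$. So $(*)$ gives $P_{n+1}\le\exp(P_n^D)$ for some $D\ge1$ independent of $n$. Also
$$a_{n+1}\ge\min\bigl(a_n\beta_n^{-1/2},\ e^{a_n}\bigr),$$
and $a_{n+1}\ge c_1\exp\exp(a_n^{1/3})$ at a flat level.

Write $\exp_j$ for the $j$th iterate of $\exp$. Say that level $n$ has *rank at most* $j$ if $P_n\le\exp_j(a_n^{1/5})$. Every level has some rank, and none has rank $0$. Let $n$ be large, of rank at most $j\ge1$. Then
$$P_{n+1}\le\exp_j\bigl(a_n^{1/5}+\log(1/\beta_n)\bigr)\quad\text{and}\quad P_{n+1}\le\exp_{j+1}\bigl(Da_n^{1/5}\bigr).$$
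If $a_{n+1}\ge a_n\beta_n^{-1/2}$, the first inequality shows that level $n+1$ has rank at most $j$. If $a_{n+1}\ge e^{a_n}$, the second shows the same. If $n$ is flat, the second shows that the rank is at most $j-1$. The rank can fall only finitely often. $\square$

## 6. Continuity up to the boundary

Fix $0<\tau<t$. Put $t_n=t/(\beta_0\cdots\beta_{n-1})$, and define $\tau_n$ likewise. Let
$$b_n=\min_x\operatorname{Im}\varphi_n(x+it_n),\qquad s_n=\sup_x\operatorname{diam}\varphi_n\bigl(x+i[\tau_n,t_n]\bigr).$$
Thus $b_n$ is the lowest height of an invariant curve, and $s_n$ measures the radial arcs beyond that curve.

**Lemma 7.** (a) *At every level, $s_n\le C(\beta_n+1/a_{n+1})\,s_{n+1}$.*

(b) *There is an absolute $\kappa_0\ge2$ with the following property. If $n$ is not flat, $\kappa\ge\kappa_0$ and $s_{n+1}\le\kappa b_{n+1}$, then*
$$s_n\le\kappa\left(1+C\frac{\log a_n}{a_n}\right)b_n.$$

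*The constants do not depend on $c_1$.*

*Proof.* Drop the index $n$, and mark level $n+1$ with a plus sign. Let $\chi(w_1),\chi(w_2)$ lie on a radial arc at level $n$, so that $|w_1-w_2|\le s^+$. Translating the arc by an integer, we may assume $|\operatorname{Re}w_1|\le1/\beta$.

Choose $l$ of least modulus so that $w_3=T^{-l}w_2$ satisfies $|\operatorname{Re}(w_3-w_1)|\le1/\beta$. The orbit under $T$ stays in $S^+$. Hence
$$|l|\le2\beta s^+,\qquad|w_2-w_3-l/\beta|\le|l|e^{-2\pi a^+},\qquad|w_1-w_3|\le3s^+.$$
Since $\chi(w_2)=\chi(w_3)+l$, integrating (9) from $w_1$ to $w_3$ proves (a).

For (b), put $Y=\min(\kappa b^+,1/\beta)$ and $h=\operatorname{Im}\chi(i/\beta)$. Then $h\ge a/2$, and so $E\le2\min(b,h)$.

If $w$ is in the range of (9), the image of the vertical ray above $w$ crosses every height above $\operatorname{Im}\chi(w)$. On that image $|X|\le C(\beta+1/\operatorname{Im}w)$. Proposition 4(a) gives
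$$M(\operatorname{Im}\chi(w)+E)\le C(\beta+1/\operatorname{Im}w).$$
Apply this to $w=i/\beta$, and to a point $w_0$, with $|\operatorname{Re}w_0|\le1/\beta$, whose image is a lowest point of the invariant curve. Then $\operatorname{Im}\chi(w_0)=b$ and $\operatorname{Im}w_0\ge b^+$. The Schwarz lemma gives $M(y+r)\le\beta+2e^{-2\pi r}M(y)$. Therefore
$$Y\,M(y_1)\le C,\qquad\text{where }y_1=\min(b,h)+E+\log\kappa.$$

If $w_1$ or $w_3$ has height less than $Y$, move it up to height $Y$ along the field $iX(\chi(w))/\chi'(w)$. By (9) this field is $i+O(1/a^+)$, so the motion takes time at most $2Y$. Its image under $\chi$ solves $\dot z=iX(z)$, and the part of the image above height $y_1$ has length at most $C$. So the image either has bounded diameter or lies below height $y_1+C$. By Proposition 4(b), its diameter is at most $Cy_1$.

The two points now have heights at least $Y$, and their real parts differ by at most $2Y$. By (9), the values of $\chi(w)-\beta w$ at them differ by at most $C\log(2+\beta s^+)$. Adding the contributions, we obtain
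$$s\le(1+1/a)\beta s^++C\log(2+\beta s^+)+C\min(b,h)+C\log\kappa.\tag{10}$$

Suppose $\beta b^+<1$. Then (10) gives $s\le C\kappa+Cb$. This is at most $\kappa b$, because $b\ge a_0$ and $\kappa\ge\kappa_0$.

Suppose $\beta b^+\ge1$. Integrating (9) from $i/\beta$ to $w_0$ gives
$$b\ge h+\beta\operatorname{Im}w_0-C\log(2+\beta\operatorname{Im}w_0).$$
Hence $\beta b^++h\le b+C\log b$. For $\kappa\ge\kappa_0$, (10) gives
$$s\le(1+1/a)\,\kappa\,(\beta b^++h)+C\kappa\log b.$$
Since $b\ge a$, this proves (b). $\square$

*Proof of Theorem 2.* For fixed $\tau$ and $t$, take $n$ so large that $\tau_n\ge1$. Then (1) gives $s_n\le t_n+C$, and the minimum principle gives $b_n\ge t_n+a_n$. So $s_n\le b_n$.

By Lemma 6 there is an $n_1$, independent of $\tau$ and $t$, such that no level $n\ge n_1$ is flat. The numbers $a_n$ grow at least geometrically from the large value $a_0$. Downward induction with Lemma 7(b) gives
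$$s_n\le2\kappa_0b_n\qquad(n\ge n_1).$$

Put $\delta_n=\limsup_{t\to0}\sup_\tau s_n/a_n$. Since $b_n\to a_n$ as $t\to0$, we have $\delta_n\le2\kappa_0$ for $n\ge n_1$. Since $\beta_na_{n+1}\le c_1a_n$, Lemma 7(a) gives, for every $n$,
$$\delta_n\le C(c_1+1/a_0)\,\delta_{n+1}\le\tfrac12\delta_{n+1}.$$
Therefore $\delta_0=0$. Thus $\varphi_0(x+it)$ converges uniformly as $t\to0$, and $\varphi_0$ extends continuously to $\overline{\mathbf H}$.

By Theorem 1, $f$ is a homeomorphism of $\overline\Delta$. So Lemma 2(a) applies to the map from $S_0$ to the lift of $\Delta$. Hence the linearizing map $\Phi$ from the unit disk onto $\Delta$ extends continuously to the closed disk.

Suppose $\Phi(\zeta_1)=\Phi(\zeta_2)$ with $|\zeta_1|=|\zeta_2|=1$. Applying the iterates of $f$ and using density, we get $\Phi(\zeta)=\Phi(\zeta\zeta_2/\zeta_1)$ on the unit circle. The identity then holds in the disk, where $\Phi$ is injective, so $\zeta_1=\zeta_2$. Thus $\partial\Delta$ is a Jordan curve. $\square$

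## 7. Some consequences for rational maps

Okuyama [O, Corollary 1] has proved that the rotation number of every periodic Siegel disk of a rational map of degree at least two satisfies the Brjuno condition. For these maps no arithmetic hypothesis remains.

**Theorem 3.** *Consider a cycle of Fatou components of a rational map of degree at least two that are Siegel disks. If no critical point lies on their boundaries, then they are Jordan domains, and their rotation number is not in $\mathcal H$.*

*Proof.* Pass to an iterate that fixes a disk $\Delta$ of the cycle. This iterate has no critical point on $\partial\Delta$. The disk has another preimage component, which we may assume contains $\infty$. Then $\Delta$ is a Siegel disk in the sense of Section 1. The first assertion follows from Okuyama's theorem and Theorem 2. The second follows from Theorem 1 and Herman's theorem. $\square$

In particular, the Lakes of Wada alternative of [R2] does not occur, and the conjecture stated in [CR] for rotation numbers in $\mathcal H$ holds.
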